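\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref, enumerate, mathrsfs}

\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{pg}[subsection]{}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Et}{Et}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\QCoh}{QCoh}
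\DeclareMathOperator{\sBr}{\mathscr{B}r}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\frX}{\mathfrak{X}}
\newcommand{\frY}{\mathfrak{Y}}
\newcommand{\sfB}{\mathsf{B}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\hA}{\widehat{\mathbb{A}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\uExt}{\underline{\mathrm{Ext}}}

\title[Azumaya Algebras on Spectral Algebraic Stacks]{A Sharp Criterion for the Existence of Azumaya Algebras on Spectral Algebraic Stacks}
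\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the quasi-compact algebraic stacks with quasi-affine diagonal on all of whose spectral enhancements every extended Brauer class is represented by an Azumaya algebra. For noetherian stacks and for stacks over a field, the condition is that no stabilizer in positive characteristic contains the additive group. In particular, all classes are represented on every quasi-geometric spectral algebraic stack of characteristic zero, with no finiteness or boundedness assumption on the structure sheaf, whereas this fails on an enhancement of $B\Ga$ over $\FF_p$. The same condition characterizes the compact generation of twisted sheaves on spectral algebraic stacks.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\begin{pg}
Grothendieck asked which classes in $\HH^2(X,\Gm)$ come from Azumaya algebras. To\"en \cite{To} showed that on a quasi-compact quasi-separated derived scheme all of them do, once Azumaya algebras are allowed to be perfect complexes. Antieau--Gepner \cite{AG} proved this for spectral schemes, Lurie \cite[11.5.3.10]{SAG} for spectral algebraic spaces, and Hall--Rydh \cite[9.3, 9.4]{HR17} for several classes of stacks. Chough \cite[1.2]{Ch} then showed that every element of the extended Brauer group $\Br^\dagger(X)$ is represented by an Azumaya algebra if $X$ is a quasi-geometric spectral algebraic stack with a quasi-finite presentation. This hypothesis forces the stabilizers of $X$ to be finite.

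In this paper we replace it by a condition on the underlying ordinary stack $X_0$, and we show that no weaker condition on $X_0$ suffices.
\end{pg}

\begin{definition}\label{admissible}
A quasi-geometric spectral algebraic stack $X$ is \emph{admissible} if the following conditions hold:
\begin{enumerate}
\item[(A1)] No stabilizer of $X_0$ at a geometric point of positive characteristic has a subgroup isomorphic to $\Ga$.
\item[(A2)] For some integer $N\geq 1$, the stack $X_0[1/N]$ has finite cohomological dimension for quasi-coherent sheaves.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
For a quasi-geometric spectral algebraic stack $X$, the following are equivalent:
\begin{enumerate}[$(i)$]
\item The stack $X$ is admissible.
\item For every representable morphism $Y\to X$ of quasi-geometric spectral algebraic stacks, and in particular for $Y=X$, every element of $\Br^\dagger(Y)$ is represented by an Azumaya algebra.
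\item For every quasi-geometric spectral algebraic stack $Y$ with $Y_0\simeq X_0$, every element of $\Br^\dagger(Y)$ is represented by an Azumaya algebra.
\item For every $\calC\in\sBr^\dagger(X)$ and every closed subset $Z\subseteq|X|$ with quasi-compact complement, the $\infty$-category $\QCoh_Z(X;\calC)$ of $\calC$-twisted sheaves supported on $Z$ is compactly generated.
\item The $\infty$-category $\QCoh(X)$ is compactly generated.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{automatic}
Condition \emph{(A2)} follows from \emph{(A1)} in each of the following cases:
\begin{enumerate}[$(a)$]
\item The stack $X_0$ is noetherian.
\item Only finitely many primes occur as characteristics of points of $X$.
\item No geometric stabilizer of $X_0$, in any characteristic, contains $\Ga$.
\end{enumerate}
In particular, every element of $\Br^\dagger(X)$ is represented by an Azumaya algebra if $X$ is defined over $\QQ$, or if the reduced identity components of its geometric stabilizers are tori.
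\end{corollary}

\begin{example}\label{examples}
Some hypothesis is necessary. Let $A$ be the trivial square-zero extension $\FF_p\oplus\bigoplus_{j\geq1}\FF_p[2j]$. The stack $B\Ga\times_{\Spec\FF_p}\Spec A$ has affine diagonal and is almost of finite presentation over $\FF_p$. By \ref{clutching} and \ref{additive}, it carries a Brauer class which no Azumaya algebra represents.

Condition (A2) is not always implied by (A1). Let $R=\prod_p\FF_p$, and let $\Ga$ act by translation on the subring $R'=R+\bigoplus_p\FF_p[x^p-x]$ of $R[x]$. For every $p$, the fiber of $[\Spec R'/\Ga]$ over $\FF_p$ is $B(\ZZ/p)$, which has infinite cohomological dimension.
\end{example}

\begin{remark}
We compare \ref{main} with earlier work.
\begin{enumerate}[(i)]
\item Chough's theorem is contained in case $(c)$ of \ref{automatic}.
\item For infinite stabilizers, Azumaya algebras have been obtained by applying compact generation theorems to $\Gm$-gerbes, as in \cite[9.3]{HR17}. Such theorems exist for quotient stacks in characteristic zero \cite{BFN}, for ordinary $\QQ$-stacks which \'etale-locally have the resolution property \cite[Theorem B]{HR17}, and for ordinary stacks of finite type over a field with affine diagonal and linearly reductive stabilizers at closed points \cite{AHR}. The closest result is due to Alper--Hall--Halpern-Leistner--Rydh \cite[1.12]{AHHR}: condition $(v)$ is equivalent to (A1) for ordinary stacks with affine diagonal whose closed points have positive characteristic.
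\item That $(v)$ implies (A1) is a theorem of Hall--Neeman--Rydh \cite[1.1]{HNR}. The weaker property that $\QCoh(X)$ is dualizable was proved by Drinfeld--Gaitsgory \cite{DG} for truncated stacks almost of finite type with affine stabilizers in characteristic zero, where they left compact generation open. Stefanich \cite{St} characterized dualizability for noetherian ordinary stacks with affine stabilizers and separated diagonal.
\end{enumerate}
Our counterexamples have unbounded structure sheaves, and we do not claim that each non-admissible stack itself carries an unrepresentable class. Note also that $(iv)$ concerns invertible quasi-coherent stacks, while \cite[1.10]{Ch} treats all compactly generated ones under its stronger hypothesis.
\end{remark}

\begin{pg}
The hardest part of the proof is in characteristic zero. A closed stratum of $X_0$ can be written as $[\Spec R/G]$, but $G$ need not be reductive, and the morphism to $BG$ need not extend to a thickening of the stratum. Any one obstruction can be killed by replacing $G$ with a unipotent extension. However, the Postnikov tower of $\calO_X$ produces infinitely many obstructions, and each enlargement of $G$ raises its cohomological dimension.

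We avoid this by filtering $BG$ instead, using Milnor's joins. One enlargement of $G$ nearly doubles the stage of the filtration over which an equivariant generator exists. Once this stage is large compared with the cohomological dimension of the group used to form the joins, the doubling continues without further enlargement. This gives the rectification theorem \ref{rectification}. We apply it to a relative de Rham stack, on which $G$ does act, and we glue the strata by results of Efimov \cite{Ef}.
\end{pg}

\subsection{Outline of the paper}
Section \ref{sec:gluing} contains two methods for gluing compact generators. Section \ref{sec:toral} treats neighborhoods of points whose stabilizers do not contain $\Ga$. In Section \ref{sec:rect} we prove the rectification theorem, and in Section \ref{sec:generation} we deduce compact generation for admissible stacks. In Section \ref{sec:brauer} we construct the counterexamples and complete the proofs of \ref{main} and \ref{automatic}.

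\subsection{Conventions}
From now on, a \emph{stack} is a quasi-geometric spectral algebraic stack \cite[2.6]{Ch}. It is thus an fpqc sheaf $X$ on connective $\mathbb{E}_\infty$-rings which has quasi-affine diagonal and admits an \emph{atlas}, meaning a fiber smooth surjection $\Spec A\to X$. An \emph{ordinary stack} is a quasi-compact algebraic stack with quasi-affine diagonal, regarded as a $0$-truncated stack. ``Representable'' means representable by (spectral) algebraic spaces. Closed subsets used as supports always have quasi-compact complement. We keep the same letter for the inverse image of a support or of a twist. Numbered references follow the arXiv versions where these exist.

\section{Gluing Compact Generators}\label{sec:gluing}

In this section, we glue compact generators along \'etale coverings and, when the cohomological dimension is finite, along stratifications.

\begin{pg}\label{twists}
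A \emph{twist} on a stack $X$ is an object $\calC$ of the extended Brauer space $\sBr^\dagger(X)$. We write $\QCoh(X;\calC)$ for its $\infty$-category of global sections. Twists on affines are \'etale-locally trivial (see \cite{AG} and \cite[\S11.5.5]{SAG}). Hence $\calC$ is trivial on some atlas, and there is a fiber sequence of \'etale sheaves
$$
B^2\GL_1\longrightarrow\sBr^\dagger\longrightarrow B\ZZ .
$$
We call $\calC$ \emph{connective} if it comes with a lift to $B^2\GL_1$. In that case $\QCoh(X;\calC)$ has a left complete t-structure and a notion of vector bundle. Its heart consists of the quasi-coherent sheaves of weight one on the associated ordinary $\Gm$-gerbe $\widetilde X_0\to X_0$.

If $f:Y\to X$ is quasi-affine, then $f_*$ identifies $\QCoh(Y;\calC)$ with the $f_*\calO_Y$-modules in $\QCoh(X;\calC)$; see \cite[\S5]{Ch}. In particular, $f_*$ is conservative and preserves colimits. Applying this to open immersions, we see that for supports $Z'\subseteq Z$ the inclusion $\QCoh_{Z'}(X;\calC)\subseteq\QCoh_Z(X;\calC)$ preserves compact objects and has quotient $\QCoh_Z(X-Z';\calC)$.
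\end{pg}

\begin{pg}\label{tools}
We use the following facts about presentable stable $\infty$-categories.
\begin{enumerate}[(a)]
\item A functor whose right adjoint is conservative and preserves colimits takes a set of compact generators to a set of compact generators.
\item (Thomason, Neeman \cite{Ne}.) Let $\calD$ be compactly generated, and let $\calA$ be the localizing subcategory generated by a set of compact objects. For every compact $c\in\calD/\calA$, the object $c\oplus c[1]$ is the image of a compact object of $\calD$.
\item (Efimov \cite[Part 1]{Ef}.) If $\calB\otimes-$ preserves fully faithful colimit-preserving functors, then $\calB$ is dualizable. A dualizable $\calB$ embeds fully faithfully in a compactly generated $\infty$-category by a functor which has a colimit-preserving right adjoint.
\end{enumerate}
\end{pg}

\begin{definition}
Let $\Et(X)\simeq\Et(X_0)$ be the category of representable, separated, quasi-compact \'etale morphisms to $X$; these are quasi-affine by Zariski's main theorem. Adapting a term of \cite{HR17}, we call a pair $(X,\calC)$ \emph{Thomason} if $\QCoh_Z(X;\calC)$ is compactly generated for every support $Z$. We call it \emph{hereditarily Thomason} if $(U,\calC)$ is Thomason for every $U\in\Et(X)$.
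\end{definition}

\begin{proposition}\label{locality}
Let $\calC$ be a twist on $X$, and let $f:X'\to X$ belong to $\Et(X)$.
\begin{enumerate}[$(a)$]
\item Let $U\subseteq X$ be a quasi-compact open substack such that $f$ is an isomorphism over the reduced complement of $U$. If $(U,\calC)$ and $(X',\calC)$ are Thomason, so is $(X,\calC)$.
\item If $f$ is surjective and $(X',\calC)$ is hereditarily Thomason, so is $(X,\calC)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The argument is that of \cite{To, HR17, Ch}. For $(a)$, put $U'=f^{-1}U$. Excision gives
$$
\QCoh_Z(X;\calC)\simeq\QCoh_Z(U;\calC)\times_{\QCoh_Z(U';\calC)}\QCoh_Z(X';\calC).
$$
The functors to $\QCoh_Z(U';\calC)$ preserve compact objects, so an object is compact if it is compact on $U$ and on $X'$. The subcategory $\QCoh_{Z-U}(X;\calC)\simeq\QCoh_{Z-U}(X';\calC)$ is compactly generated. By \ref{tools}(b) applied on $X'$, for each compact $c\in\QCoh_Z(U;\calC)$ the object $c\oplus c[1]$ extends to a compact object of $\QCoh_Z(X;\calC)$. These extensions and the compact objects supported on $Z-U$ generate.

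For $(b)$ we use \'etale d\'evissage \cite[Theorem D$'$]{HR18}. It says that a property of objects of $\Et(X_0)$ descends along all surjections if it passes to sources of morphisms, descends along finite surjections, and glues in the situation of $(a)$. For being hereditarily Thomason, the first condition holds by definition and the third by $(a)$. The second follows from \ref{tools}(a), because for a finite \'etale surjection $g$ the functor $g_*$ is left adjoint to the conservative functor $g^*$.
\end{proof}

\begin{pg}
The next lemma says that an atlas is descendable in the sense of Mathew \cite[\S3.3]{Ma}. For descendability on ordinary stacks, compare \cite[\S7]{Ha}.
\end{pg}

\begin{lemma}\label{descendable}
Suppose that $X_0$ has cohomological dimension $d<\infty$. Let $p:U\to X$ be an atlas, and let $I=\fib(\calO_X\to p_*\calO_U)$. Then $I^{\otimes n}\to\calO_X$ is null for $n\geq d+2$.
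\end{lemma}
\begin{proof}
Put $F=I^{\otimes n}[n]$. By the Postnikov tower of $\calO_X$, it suffices to show that $\Ext^m(F,M)=0$ for $m>d+1$ and every discrete $M$. This is a statement about $X_0$. By \cite[Theorem A]{Ry23} and \cite[Theorem C, Appendix B]{Ry15}, there is an affine morphism $h:X_0\to S$ to an ordinary stack of finite type over $\ZZ$ such that $U_0\to X_0$ is pulled back from an atlas $U_S\to S$. Let $F_S$ be the analogue of $F$ on $S$. The group in question is $\Ext^m(F_S,h_*M)$.

The complex $F_S$ is bounded, with countably generated cohomology sheaves. It is represented by a bounded complex of quasi-coherent sheaves \cite[C.1]{HNR}. Hence it is the colimit of a sequence $K_1\to K_2\to\cdots$ of uniformly bounded complexes of coherent sheaves.

On $U_S$, the complex $F_S$ is a tensor power of a direct summand of a \v{C}ech complex of $U_S\times_SU_S$. It is therefore represented there by a bounded complex of flat modules in cohomological degrees $\geq0$. By Lazard's theorem, applied one degree at a time, $K_i\to F_S$ factors on $U_S$ through a bounded complex of finite free modules in degrees $\geq0$. The same is then true of $K_i\to K_j$ for large $j$. It follows that the inverse system of quasi-coherent sheaves $\{\uExt^b(K_i,h_*M)\}_i$ is pro-zero for every $b>0$.

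All the sheaves $\uExt^b(K_i,h_*M)$ are $h_*\calO_{X_0}$-modules, so they have no cohomology above degree $d$. By the local-to-global spectral sequence, $\{\Ext^m(K_i,h_*M)\}_i$ is pro-zero for $m>d$. The Milnor sequence now gives the required vanishing.
\end{proof}

\begin{proposition}\label{extension}
Suppose that $X_0$ has finite cohomological dimension. Let $\calB=\QCoh_Z(X;\calC)$, and let $\calA\subseteq\calB$ be a localizing subcategory generated by compact objects of $\calB$. If $\calB/\calA$ is compactly generated, so is $\calB$.
\end{proposition}
\begin{proof}
Let $p:U\to X$ be an atlas which trivializes $\calC$, with \v{C}ech nerve $U_\bullet$. By \ref{descendable} and \cite[\S3.3]{Ma}, every presentable $\QCoh(X)$-module satisfies descent along $\calO_X\to p_*\calO_U$. Thus, for every presentable stable $\calE$,
$$
\calB\otimes\calE\simeq\Tot\bigl(\QCoh_Z(U_\bullet;\calC)\otimes\calE\bigr).
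$$
Each $\QCoh_Z(U_n;\calC)$ is generated by the pullback of a Koszul complex on $U$, so tensoring with it preserves fully faithful functors. The same then holds for $\calB$, which is dualizable by \ref{tools}(c).

A dualizable extension of compactly generated $\infty$-categories is compactly generated, again by \cite{Ef}; here is the argument. Embed $\calB$ in a compactly generated $\calD$ as in \ref{tools}(c). The functors $\calB\to\calD$ and $\calB/\calA\to\calD/\calA$ preserve compact objects. For compact $c\in\calB/\calA$, lift $c\oplus c[1]$ to a compact object of $\calD$ by \ref{tools}(b). This lift is an extension of an object of $\calB$ by an object of $\calA$, so it lies in $\calB$. The lifts and the compact objects of $\calA$ generate $\calB$.
\end{proof}

\section{Points with Toral Stabilizers}\label{sec:toral}

We call a point \emph{toral} if its geometric stabilizer does not contain $\Ga$. Equivalently, the reduced identity component of the stabilizer is a torus \cite[4.1]{HNR}. In this section, we construct compact generators near such points. A finite flat covering of $X_0$ need not lift to $X$, so we lift certain vector bundles instead.

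\begin{definition}
An ordinary stack $S$ is \emph{standard} if there are a finite locally free surjection $q:V\to S$ and an affine morphism $V\to B\Gm^n$ such that each of the tautological line bundles $L_1,\dots,L_n$ on $V$ has a positive power which is pulled back from $S$. An ordinary stack which is affine over a standard one is standard.
\end{definition}

\begin{lemma}\label{charts}
Let $x$ be a toral point of an ordinary stack $S$. Then $x$ lies in the image of a standard object of $\Et(S)$.
\end{lemma}
\begin{proof}
\emph{Step 1: a flat chart.} Over a finite extension $k_1$ of the residue field, the residual gerbe $\calG_x$ has a point whose stabilizer contains a split torus $\TT$ with finite quotient. This gives a finite syntomic morphism $B\TT_{k_1}\to\calG_x$. By \cite[1.4]{AHHR}, it is the fiber over $\calG_x$ of a syntomic morphism to $S$ whose source is affine over some $B\GL_m$. By \cite[1.6]{AHHR}, an \'etale neighborhood of $B\TT_{k_1}$ in this source is the quotient of an affine scheme by a group scheme which extends $\TT_{k_1}$ and is an extension of a finite \'etale group by a group of multiplicative type. \'Etale-locally on its base, the latter group is $\TT$ near our point.

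We obtain a flat morphism of finite presentation $f:W=[\Spec A/\TT]\to S$ whose fiber over $\calG_x$ is \'etale over $B\TT_{k_1}$. We also obtain a $\TT$-fixed geometric point $w:\Spec k\to\Spec A$ over $x$, at which $\TT_k$ embeds in the stabilizer $G$ of $f(w)$.

\emph{Step 2: $f$ is quasi-affine near $w$.} Let $\calA$ be the underived direct image of $\calO_S$ along the diagonal, so that $S\to\Spec_{S\times S}\calA$ is an open immersion. Taking fibers at $(f(w),f(w))$ gives a homomorphism $\calA\otimes k\to\calO(G)$. Its image $C$ is stable under left and right translations. It is also stable under inversion, by the symmetry of $S\times S$. Hence $C$ is a Hopf subalgebra, and $G\to\Spec C$ is faithfully flat. This morphism is also a monomorphism, so $C=\calO(G)$.

Choose an atlas $U\to S$ and a lift $u\in U(k)$ of $f(w)$. The quasi-affine $\TT$-scheme $Q=\Spec A\times_SU$ has a point $z=(w,u,\mathrm{id})$. The pullback of $\calA$ to $\Spec A\times U$ is a graded algebra which maps to $\Gamma(Q,\calO)$. By the previous paragraph, its fiber at $(w,u)$ surjects onto the ring of functions on the orbit $\TT z\simeq\TT_k$. Thus $Q$ has a homogeneous function of every degree which does not vanish at $z$. By flat base change, the underived counits $f^*f_*L_i^{\pm1}\to L_i^{\pm1}$ are surjective at $w$.

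Replace $W$ by a quasi-compact open neighborhood of $w$ on which these maps are surjective, and replace $Q$ by its inverse image. Now at every point of $Q$ there are non-vanishing homogeneous functions of all degrees. Since $Q$ is quasi-affine, each point has an affine neighborhood $Q_t$ with $t$ homogeneous. After multiplying $t$ by suitable homogeneous functions, we may assume that $t$ has degree zero and that $Q_t$ has homogeneous units of all degrees. Then $[Q_t/\TT]$ is an affine scheme. So $W\times_SU=[Q/\TT]$ is covered by affine non-vanishing loci of global functions, and $f$ is quasi-affine. Shrinking $W$ again, we may assume that $f$ is also quasi-finite. The stack $W$ remains quasi-affine over $B\TT$.

\emph{Step 3: a finite chart.} Let $H\to S$ parametrize the open and closed subspaces of $W$ which are finite over the base. This morphism is representable, separated and \'etale; see the proof of \cite[4.1]{HR18}. The universal family $q:V\to H$ is finite locally free, and $V\to W$ is representable, separated and \'etale. The connected component of $w$ in its fiber defines $h\in H(k)$, over which $V$ has exactly one point $v$. Replace $H$ by a quasi-compact neighborhood of $h$ on which $q$ has constant degree $d$. Then $V$ is the quotient of a quasi-affine scheme by $\TT$, and $v$ is a fixed point because $\TT$ is connected.

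Let $N_i=\det(q_*L_i)\otimes\det(q_*\calO_V)^{-1}$. The fiber $V_h$ is local, so $\Gamma(V_h,L_i)\simeq\calO(V_h)\otimes L_i|_v$ as representations of $\TT$. Hence $\TT$ acts trivially on the fiber of $q^*N_i\otimes L_i^{-d}$ at $v$. A homogeneous function which is non-zero at a fixed point has degree zero. Therefore the loci $V_t$, with $t\in\Gamma(V,\calO)$ and $t(v)\neq0$, form a basis of neighborhoods of $v$. A sufficiently small $V_t$ is affine over $B\TT$. By the linear reductivity of $\TT$, we may also assume that each $q^*N_i\otimes L_i^{-d}$ is trivial on it.

Let $S'\subseteq H$ be the locus where the norm of $t$ is invertible. It contains $h$, since $v$ is the only point over $h$. Its inverse image in $V$ is the non-vanishing locus of a function on $V_t$. Hence $S'$ is standard.
\end{proof}

\begin{lemma}\label{standard}
Let $\calC$ be a connective twist on $X$ whose gerbe $\widetilde X_0$ is standard. Then $(X,\calC)$ is hereditarily Thomason.
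\end{lemma}
\begin{proof}
Put $S=\widetilde X_0$, and let $q:V\to S$ be as in the definition. We first show that the non-vanishing loci of sections of line bundles form a basis of the topology of $S$. Let $Z\subseteq|S|$ be closed, and let $y\notin Z$. Some homogeneous function $t$ vanishes on $q^{-1}Z$ but not at every point over $y$. After passing to a power, $t$ is a section of $q^*N$ for a line bundle $N$ on $S$. The non-leading coefficients of the characteristic polynomial of $t:q_*\calO_V\to q_*\calO_V\otimes N$ are sections of powers of $N$. They all vanish on $Z$, and one of them does not vanish at $y$. Since a line bundle of non-zero weight has no non-zero sections, we may use only line bundles which come from $X_0$.

Call a vector bundle $E$ on $S$ \emph{projective} if $\HH^i(S,E^\vee\otimes F)=0$ for all $i>0$ and all quasi-coherent sheaves $F$. This property passes to direct summands and to tensor products with vector bundles. If $L$ is a monomial in the $L_i^{\pm1}$, then
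$$
\HH^i(S,q_*L\otimes F)=\HH^i(V,L\otimes q^*F).
$$
So the bundles $(q_*L)^\vee$ are projective, and every non-zero $F$ receives a non-zero map from one of them.

A projective bundle $E$ of weight one (resp.\ zero) lifts to a vector bundle $E'$ in $\QCoh(X;\calC)$ (resp.\ $\QCoh(X)$). Indeed, the obstructions along the Postnikov tower of $X$ lie in the groups $\HH^{n+2}(X_0,E^\vee\otimes E\otimes\pi_n\calO_X)$, which vanish. By left completeness, $\pi_0\Map(E',M)=\Hom(E,\pi_0M)$ for every object $M$. Hence the lifts $P_\alpha$ of the weight one parts of the bundles $(q_*L)^\vee$ are compact generators of $\QCoh(X;\calC)$.

Now write a given support $Z$ as the common zero locus of sections $s_1,\dots,s_r$ of line bundles $N_1,\dots,N_r$ on $X_0$. Let $E$ be the weight zero part of $(q_*\calO_V)^\vee\otimes q_*\calO_V$. It is projective and has positive rank everywhere. Lift $s_i:E\to E\otimes N_i$ to a map of vector bundles on $X$, and let $K_i$ be its cofiber. Locally, $K_i$ is a non-empty finite sum of copies of the cofiber of $s_i$ on $\calO_X$. So tensoring with $K_i^\vee$ is conservative on objects supported on $Z$. It follows that the objects $P_\alpha\otimes K_1\otimes\cdots\otimes K_r$ are compact generators of $\QCoh_Z(X;\calC)$.

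Finally, let $U\in\Et(X)$. Then $\widetilde U_0$ is open in a stack which is affine over $S$, hence standard. By the first paragraph, $\widetilde U_0$ is a finite union of standard open substacks. Therefore $(U,\calC)$ is Thomason by \ref{locality}$(a)$.
\end{proof}

\begin{proposition}\label{toral}
Let $\calC$ be a connective twist on $X$, and let $K\subseteq|X|$ be a closed set of toral points. Then $K$ has a quasi-compact open neighborhood $X'$ such that $(X',\calC)$ is Thomason.
\end{proposition}
\begin{proof}
The points of $\widetilde X_0$ over $K$ are toral. By \ref{charts}, they lie in the images of finitely many standard objects of $\Et(\widetilde X_0)$. Since $\Gm$ is connected, these are pulled back from objects of $\Et(X)$. Let $X'$ be the union of their images, and apply \ref{standard} and \ref{locality}.
\end{proof}

\section{Rectification of Homotopy Actions}\label{sec:rect}

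In this section, all groups $G$ are linear algebraic groups over $\QQ$. A \emph{unipotent extension} of $G$ is a surjection $G'\to G$ with unipotent kernel. We show that equivariance up to homotopy yields coherent equivariance after passing to such an extension.

\begin{pg}
The stack $BG$ has finite cohomological dimension, and the finite-dimensional representations of $G$ are compact generators of $\QCoh(BG)$; see \cite[Theorems A and B]{HR15}. We write $I_G\in\QCoh(BG)$ for the fiber of $\QQ\to\calO(G)$.
\end{pg}

\begin{lemma}\label{killing}
Let $G'\to G$ be a unipotent extension, and let $c:\QQ\to H$ be a morphism in $\QCoh(BG')$ which lifts to $H\otimes I_G^{\otimes2}$. Then $c$ vanishes on some unipotent extension of $G'$. In particular, if $N$ is any representation of $G$ and $n\geq2$, then each class in $\HH^n(G,N)$ vanishes on some unipotent extension of $G$.
\end{lemma}
\begin{proof}
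The object $I_G^{\otimes2}=(\calO(G)/\QQ)^{\otimes2}[-2]$ is a filtered colimit of objects $V[-2]$ with $V$ finite-dimensional. Since $\QQ$ is compact, $c$ lifts to some $H\otimes V[-2]$. The map $V[-2]\to\QQ$ is a class in $\HH^2(G',V^\vee)$. This class defines an extension of $G'$ by the vector group $V^\vee$, and it vanishes on that extension. Hence so does $c$.

A class $\QQ\to N[n]$ with $n\geq2$ lifts to $N[n]\otimes I_G^{\otimes2}$. Indeed, the two obstructions lie in $\HH^n(G,N\otimes\calO(G))$ and $\HH^{n-1}(G,N\otimes(\calO(G)/\QQ)\otimes\calO(G))$, and both groups are zero.
\end{proof}

\begin{pg}\label{linearization}
Let $\Sm$ be the category of smooth affine $\QQ$-schemes. We work with presheaves of spaces on $\Sm$, without sheafifying. Let $\sfB G$ be the presheaf $T\mapsto B(G(T))$, which is the geometric realization of $G^\bullet$. A representation $N$ defines a coefficient system $T\mapsto N\otimes\calO(T)$ on $\sfB G$, whose cohomology is $\HH^*(G,N)$.

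Let $\calD$ be a stable quasi-coherent stack on $BG$. It assigns a presentable stable $\calO(T)$-linear $\infty$-category $\calD_T$ to each $T\to BG$ with $T$ affine, compatibly with extension of scalars. For a presheaf $E$ over $\sfB G$, we put
$$
\calD(E)=\lim_{T\to E}\calD_T,\qquad\QCoh(E)=\lim_{T\to E}\Mod_{\calO(T)}.
$$
Both constructions take colimits to limits, and $\QCoh(\sfB G)=\QCoh(BG)$. We call $P\in\calD(E)$ a \emph{local generator} if its value at every $T\to E$ is a compact generator. In that case the pointwise mapping modules define an object $\uHom(P,M)\in\QCoh(E)$ for each $M\in\calD(E)$.

Let $D$ be an object of the fiber $\calD_*$ at the base point, and let $D_T$ be its pullback to $T\in\Sm$. Let $\Aut_G(D)(T)$ be the group of pairs consisting of an element $g\in G(T)$ and a homotopy class of equivalences $g^*D_T\simeq D_T$. A \emph{homotopy linearization} of $D$ is a section of $\Aut_G(D)\to G$ in the category of presheaves of groups.
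\end{pg}

\begin{theorem}\label{rectification}
Suppose that $\calD_*$ has a compact generator $D$ which admits a homotopy linearization. Then there is a unipotent extension $G'\to G$ such that $\calD(\sfB G')$ contains a local generator. Consequently, $\calD(\sfB G')$ is compactly generated.
\end{theorem}
\begin{proof}
Let $E_1=\Spec\QQ\to\sfB G$ be the base point, and let $E_s$ be its $s$-fold join over $\sfB G$. Here the join $E*E'$ is the pushout of $E\leftarrow E\times_{\sfB G}E'\to E'$. We have $E_{r+s}=E_r*E_s$, and we include $E_r$ as the first factor. The fibers of $E_s(T)\to\sfB G(T)$ are $s$-fold joins of the set $G(T)$. They are therefore connected for $s\geq2$, and $\colim E_s=\sfB G$. Moreover, $E_s$ is the colimit, over the non-empty subsets $J\subseteq\{1,\dots,s\}$, of the fiber powers $E_1^J\simeq G^{|J|-1}$. Representable presheaves have no higher cohomology. Hence the cohomology of $E_s$, with arbitrary coefficients, vanishes in degrees $\geq s$.

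\emph{Step 1: a local generator on $E_5$.} Consider the space of pairs consisting of a map $T\to\sfB G$ and an object of the corresponding $\calD_T$. Let $\calM(T)$ be the component of the pair formed by the constant map and $D_T$. Then $\pi_1\calM=\Aut_G(D)$. Since $D$ is compact,
$$
\pi_n\calM(T)=\pi_{n-1}\End(D)\otimes\calO(T)\qquad(n\geq2),
$$
and $\pi_1\calM(T)$ acts on this group $\calO(T)$-linearly. The linearization gives a map $\sfB G\to\tau_{\leq1}\calM$ and makes each $\pi_{n-1}\End(D)$ a representation of $G$. The successive obstructions to lifting this map to $\tau_{\leq n}\calM$ lie in $\HH^{n+1}(G,\pi_{n-1}\End(D))$.

Applying \ref{killing} twice, we obtain a lift to $\tau_{\leq3}\calM$ after replacing $G$ by a unipotent extension. \emph{From now on we fix this group $G$, and the joins $E_s$ are formed with it.} The remaining obstructions have degree at least $5$, so they vanish on $E_5$. We obtain a map $E_5\to\calM$, and hence a local generator in $\calD(E_5)$.

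\emph{Step 2: the obstruction to doubling.} Let $G'\to G$ be a unipotent extension. Put $B=\sfB G'$ and $E'_r=E_r\times_{\sfB G}B$. Suppose that $P\in\calD(E'_s)$ is a local generator. For $1\leq r\leq s$, let $\pi:E'_r\to B$ and $\varpi:E'_r\times_BE'_r\to B$ be the projections. Restriction to the diagonal defines
$$
H_r=\cofib\bigl(\varpi_*\uHom(\mathrm{pr}_1^*P,\mathrm{pr}_2^*P)\longrightarrow\pi_*\uHom(P,P)\bigr)\in\QCoh(BG').
$$
The identity of $P$ gives a morphism $c_r:\QQ\to H_r$, and the restriction map $H_r\to H_{r-1}$ takes $c_r$ to $c_{r-1}$. These constructions commute with base change in $B$. Indeed, $\pi_*$ and $\varpi_*$ are finite limits of direct images along maps whose fibers are of the form $G^m\times T\to T$.

We claim that \emph{if $r\geq2$ and $c_r=0$, then $P|_{E'_r}$ extends to a local generator on $E'_{2r}$.} The vanishing of $c_r$ gives a morphism $\theta:\mathrm{pr}_1^*P\to\mathrm{pr}_2^*P$ which is homotopic to the identity on the diagonal. Since $E'_r\to B$ has connected fibers, every $T$-point of $E'_r\times_BE'_r$ is homotopic to a point of the diagonal. So $\theta$ is an equivalence. The triple $(P,P,\theta)$ is then an object of $\calD(E'_r*E'_r)$. It is a local generator because every $T$-point of the join lifts to one of the two factors.

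\emph{Step 3: divisibility of the obstruction.} We have $E'_r=E'_{r-1}*E'_1$, so the two maps $E'_{r-1}\times_BE'_1\to E'_r$ are homotopic over $B$. In other words, after the base change $E'_1\to B$, the inclusion $E'_{r-1}\to E'_r$ factors through the new base. The cofiber in Step 2 is contravariantly functorial in the presheaf carrying $P$, and it is zero when that presheaf is the base itself. Therefore $H_r\to H_{r-1}$ becomes null on $E'_1$.

By adjunction and the projection formula, the composite $H_r\to H_{r-1}\to H_{r-1}\otimes\calO(G)$ is null. Thus $H_r\to H_{r-1}$ lifts to $H_{r-1}\otimes I_G$. By iteration, \emph{$c_{s-m}$ lifts to $H_{s-m}\otimes I_G^{\otimes m}$ for every $m<s$.}

\emph{Step 4: iteration.} By \ref{descendable}, there is $e\geq2$ such that $I_G^{\otimes e}\to\QQ$ is null. This integer does not depend on $G'$.

First take $m=2$ in Step 3. By \ref{killing}, the class $c_{s-2}$ vanishes after we enlarge $G'$. Step 2 then gives a local generator on $E'_{2s-4}$. Since $2s-4>s$ for $s\geq5$, finitely many such enlargements lead from Step 1 to a local generator $P_0$ on some $E'_{s_0}$ with $s_0>2e$.

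Now fix $G'$ and take $m=e$. For any local generator $P_j$ on $E'_{s_j}$ with $s_j>2e$, the class $c_{s_j-e}$ is zero. So the restriction of $P_j$ to $E'_{s_j-e}$ extends to a local generator $P_{j+1}$ on $E'_{s_{j+1}}$, where $s_{j+1}=2(s_j-e)>s_j$. The restrictions $P_j|_{E'_{s_j-e}}$ form a compatible sequence. They define a local generator
$$
P\in\lim_j\calD(E'_{s_j-e})=\calD(\sfB G').
$$

Finally, the functor $-\otimes P:\QCoh(BG')\to\calD(\sfB G')$ has the right adjoint $\uHom(P,-)$, which is conservative and preserves colimits. Hence $\calD(\sfB G')$ is compactly generated by \ref{tools}(a).
\end{proof}

\section{Compact Generation of Twisted Sheaves}\label{sec:generation}

In this section, we prove that $(i)$ implies $(iv)$ in \ref{main}. Most of the work concerns the formal neighborhood of a stratum in characteristic zero.

\begin{pg}\label{good}
We consider accessible \'etale sheaves on connective $\mathbb{E}_\infty$-algebras over $\QQ$. The de Rham stack of such a sheaf $F$ is given by $F_\dR(A)=F((\pi_0A)_\red)$. We write $\hA^n$ for the formal completion of $\mathbb{A}^n_\QQ$ at the origin.

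Let us call $f:F'\to F$ a \emph{good cover} if, for every $\Spec A\to F$, the pullback functor $\Mod_A\to\QCoh(F'\times_F\Spec A)$ is conservative and preserves limits. If this condition holds for $A$, then it holds for every $A$-algebra, and the left adjoints commute with extension of scalars. This is because pullback commutes with restriction of scalars, which is conservative and preserves limits. Passing to the limit over a covering sieve \cite[4.7.4.18]{HA}, we find that the condition can be checked \'etale-locally on each $\Spec A$. We also find that for a good cover $f$, the functor $f^*$ is conservative and has a left adjoint $f_\sharp$ which commutes with base change.

It follows that good covers are stable under base change and composition, and that $f$ is a good cover whenever $h$ and $f\circ h$ are. By \ref{tools}(a), the functor $f_\sharp$ takes compact generators to compact generators.
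\end{pg}

\begin{lemma}\label{good examples}
The following morphisms are good covers:
\begin{enumerate}[$(a)$]
\item The morphisms $\Spec\QQ\to\hA^n$ and $\hA^n\to\Spec\QQ$.
\item The morphism $Y\to X\times_{X_\dR}Y_\dR$, where $X$ is a stack over $\QQ$ and $Y\to X$ is smooth with $Y$ affine.
\item The morphism $BG'\to(BG)_\dR$, where $G'\to G$ is a unipotent extension.
\end{enumerate}
\end{lemma}
\begin{proof}
$(a)$ Over a point of $\hA^n$, pullback along the first morphism is tensoring with a Koszul complex on nilpotent elements. This is conservative and preserves limits. The second morphism is a good cover because the composite of the two is the identity.

$(b)$ A point $\Spec A$ of the target consists of a point of $X$ and a section of the smooth $A$-scheme $Y\times_X\Spec A$ over $(\pi_0A)_\red$. Locally on $A$, choose \'etale coordinates which vanish on this section. They identify the fiber with $\hA^n\times\Spec A$, so $(a)$ applies.

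$(c)$ The morphism $BG'\to BG$ is locally a base change of $BK\to\Spec\QQ$, where $K$ is the kernel. For a finite-dimensional representation $V$ of $K$, the complex $\Gamma(BK,V^\vee)$ is perfect. Hence $M\mapsto\Gamma(BK,V^\vee\otimes M)$ preserves limits of $\QQ$-modules. Since the $V$ generate, $BK\to\Spec\QQ$ is a good cover. The morphism $BG\to(BG)_\dR$ is locally a base change of $F\to\Spec\QQ$, where $F=BG\times_{(BG)_\dR}\Spec\QQ$. The section $\Spec\QQ\to F$ is a good cover by $(b)$, and therefore so is $F\to\Spec\QQ$.
\end{proof}

\begin{pg}
The homotopy linearization needed for \ref{rectification} will come from the following lemma. A subscript $T$ denotes the product with $T\in\Sm$.
\end{pg}

\begin{lemma}\label{koszul}
Let $X$ be a stack over $\QQ$, let $Z\subseteq X_0$ be a finitely presented closed substack, and let $Z'=\Spec R\to Z$ be a torsor under a linear algebraic group $G$. Then there exist:
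\begin{enumerate}[$(a)$]
\item a smooth morphism $Y\to X$ with $Y$ affine and $Y\times_XZ=Z'$;
\item finitely many functions on $Y$ whose derived zero locus $W$ satisfies $W_0=Z'$;
\item a unipotent extension $G'\to G$ and homomorphisms $G'(T)\to\pi_0\Aut_{X_T}(W_T)$, natural in $T\in\Sm$, which lift the action on $Z'$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[1.2]{AHHR}, a smooth morphism from an affine scheme to a closed substack of $X_0$ is the restriction of a smooth morphism $Y_0\to X_0$ with $Y_0$ affine. We apply this to $Z'\to Z$. The result lifts along the Postnikov tower of $X$, since the obstructions lie in higher quasi-coherent cohomology of $Y_0$. This gives $(a)$.

Let $J$ be the ideal of $Z'$ in $Y_0$, and put $\Lambda=L_{Z'/X}$. The ideal $J$ is pulled back from $X_0$, so the differential $J/J^2\to\Omega_{Z'/Z}$ is zero. Hence $\pi_0\Lambda=\Omega_{Z'/Z}$ and $\pi_1\Lambda=J/J^2$. Since $G$ acts on $Z'$ over $X$, the complex $\Lambda$ is equivariant. Choose a finite-dimensional representation $V$ and an equivariant surjection $E=V\otimes R\to J/J^2$. Lift a basis of $V$ to elements $f_1,\dots,f_r\in J$. After shrinking $Y$ around $Z'$, these generate $J$. Let $W$ be their derived zero locus. This gives $(b)$, and
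$$
L:=L_{W/X}|_{Z'}\simeq\Omega_{Z'/Z}\oplus E[1].
$$
The cofiber $L_{Z'/W}$ of $L\to\Lambda$ is $2$-connective, and its second homotopy group is $\Pi=\pi_1\calO_W$. We obtain an exact sequence
$$
\Pi\xrightarrow{\ \partial\ }E\longrightarrow J/J^2\longrightarrow0 .
$$

Fix $g\in G(T)$. Let $\calE_g$ be the set of homotopy classes of $X_T$-morphisms $W_T\to W_T$ which induce $g$ on $Z'_T$. Let $\calE'_g$ be the set of components of the space of lifts of $g^*L_T\to g^*\Lambda_T\simeq\Lambda_T$ to $L_T$. We claim that taking differentials gives a bijection $\calE_g\to\calE'_g$, and that both sets are non-empty torsors under $\Hom(g^*E_T,\Pi_T)$.

The space $\Map_{X_T}(Z'_T,W_T)$ is discrete, so $\calE_g$ is the set of components of the space of extensions of $g$ to $W_T$. We extend along the Postnikov tower of $W_T$. At stage $n\geq1$, the obstruction lies in $\Ext^{n+1}(g^*L_T,\pi_n\calO_{W_T})$ and the ambiguity lies in $\Ext^n(g^*L_T,\pi_n\calO_{W_T})$. The first group always vanishes, and the second vanishes for $n\geq2$. So only the extension to $\tau_{\leq1}W_T$ matters. This is the square-zero extension of $Z'_T$ classified by $\Lambda_T\to L_{Z'_T/W_T}\to\Pi_T[2]$; see \cite[\S7.4]{HA}. Thus $\calE_g$ classifies null-homotopies of the composite $g^*L_T\to\Pi_T[2]$. Likewise $\calE'_g$ classifies null-homotopies of $g^*L_T\to L_{Z'_T/W_T}$, and the null-homotopy attached to an element of $\calE_g$ is induced by the one attached to its differential. The fiber of $L_{Z'_T/W_T}\to\Pi_T[2]$ is $3$-connective, while $L$ has projective amplitude at most $1$. The claim follows.

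Let $\calG(T)$ be the set of pairs $(g,\lambda)$, where $\lambda\in\calE'_g$ induces on $\pi_1$ the given linearization $g^*E_T\simeq E_T$. Such a $\lambda$ is an equivalence, since $\pi_0L=\pi_0\Lambda$. Thus $\calG(T)$ is a group. As differentials are compatible with composition, the claim gives a natural homomorphism $\calG(T)\to\pi_0\Aut_{X_T}(W_T)$.

Changing $\lambda\in\calE'_g$ by $h\in\Hom(g^*E_T,\Pi_T)$ changes $\pi_1\lambda$ by $\partial h$. Both $\pi_1\lambda$ and the linearization of $E$ cover the action on $J/J^2$, and $E$ is free. So $\calG(T)\to G(T)$ is surjective. Its kernel consists of the elements $1+h$ with $\partial h=0$, and these satisfy
$$
(1+h)(1+h')=1+h+h'+h\partial h'=1+h+h'.
$$
The kernel is therefore $N\otimes\calO(T)$, where $N=\Hom_R(E,\ker\partial)$, and conjugation acts on it $\calO(T)$-linearly. Taking $T=G$, we see that $\calG\to G$ has a section as a map of presheaves of sets. Hence $\calG$ is classified by an element of $\HH^2(G,N)$. By \ref{killing}, some unipotent extension $G'\to G$ lifts to $\calG$. This gives $(c)$.
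\end{proof}

\begin{proposition}\label{stratum}
Let $X$ be a stack over $\QQ$, and let $Z\subseteq X_0$ be a finitely presented closed substack which is quasi-affine over $B\GL_n$. Then $\QCoh_Z(X)$ is compactly generated.
\end{proposition}
\begin{proof}
We first find an affine morphism from $Z$ to some $BG$. Write $Z=[Q/\GL_n]$ with $Q$ quasi-affine. The complement of $Q$ in its affine hull is the zero set of a finite-dimensional subrepresentation of $\Gamma(Q,\calO)$. This gives an equivariant affine morphism $Q\to\mathbb{A}^m-\{0\}$. The composite
$$
Z\longrightarrow[(\mathbb{A}^m-\{0\})/\GL_n]\longrightarrow[(\mathbb{A}^m-\{0\})/\GL_m]\times B\GL_n
$$
is affine, since the second arrow is a base change of the diagonal of $B\GL_m$. Its target is $BG$, where $G$ is the product of $\GL_n$ with the stabilizer of a non-zero vector. Let $Z'\to Z$ be the resulting $G$-torsor. Then $Z'$ is affine, and we choose $Y$, $W$ and $G'$ as in \ref{koszul}.

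Let $\frX=X\times_{X_\dR}Z_\dR$ be the formal completion of $X$ along $Z$. Restriction is an equivalence $\QCoh_Z(X)\simeq\QCoh(\frX)$: for affine $X$ this is \cite[\S7.1]{GR}, and the general case follows by taking limits. Although $Z\to BG$ need not extend to $\frX$, it induces a morphism $\frX\to(BG)_\dR$. We define a stable quasi-coherent stack $\calD$ on $BG$ by
$$
\calD_T=\QCoh(\frX\times_{(BG)_\dR}T).
$$
Its fiber at the base point is $\QCoh(\frY)$, where $\frY=X\times_{X_\dR}Z'_\dR$ and $G$ acts through $Z'$.

The natural morphism $w:W\to\frY$ factors through the completion $\widehat Y$ of $Y$ along $Z'$. Here $W\to\widehat Y$ is a base change of $\Spec\QQ\to\hA^r$, and $\widehat Y\to\frY$ is a base change of the morphism in \ref{good examples}$(b)$. So $w$ is a good cover, and $D=w_\sharp\calO_W$ is a compact generator of $\QCoh(\frY)$.

Let $\phi$ be an $X_T$-automorphism of $W_T$ which lifts $g\in G(T)$. The space of $X_T$-morphisms $W_T\to\frY_T$ is the set of $X_T$-morphisms $(Z'_T)_\red\to Z'_T$. Hence there is an essentially unique homotopy $w_T\circ\phi\simeq g\circ w_T$ over $X_T$. It gives an equivalence
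$$
g^*D_T\simeq(w_T)_\sharp\,\phi^*\calO_{W_T}\simeq D_T.
$$
By the same uniqueness, the homotopy class of this equivalence depends only on the class of $\phi$ in $\pi_0\Aut_{X_T}(W_T)$, and it is compatible with composition and with change of $T$. Thus \ref{koszul}$(c)$ gives a homotopy linearization of $D$ for the group $G'$.

By \ref{rectification}, there is a unipotent extension $G''\to G'$ for which
$$
\calD(\sfB G'')\simeq\QCoh(\frX\times_{(BG)_\dR}BG'')
$$
is compactly generated. The projection $\frX\times_{(BG)_\dR}BG''\to\frX$ is a good cover by \ref{good examples}$(c)$. Hence $\QCoh(\frX)$ is compactly generated.
\end{proof}

\begin{proposition}\label{rational}
If $X$ is a stack over $\QQ$ and $\calC$ is a connective twist, then $(X,\calC)$ is Thomason.
\end{proposition}
\begin{proof}
Over $\QQ$, the functor $\GL_1$ is represented by the flat group scheme $\Gm$. So $\calC$ defines a $\Gm$-gerbe $\widetilde X\to X$, which is again a stack, and $\QCoh_Z(X;\calC)$ is the direct factor of weight one in $\QCoh_Z(\widetilde X)$. We may therefore assume that $\calC$ is trivial. The stack $X_0$ has finite cohomological dimension by \cite[2.1]{HR15}.

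By approximation \cite{Ry23}, a given support $Z$ underlies a finitely presented closed substack of $X_0$. By \cite[2.6]{HR15}, there are finitely presented closed substacks $\emptyset=Z^0\subseteq Z^1\subseteq\cdots\subseteq Z^r$ with $|Z^r|=Z$, such that each $Z^i-Z^{i-1}$ is quasi-affine over some $B\GL_n$. The subcategory $\QCoh_{Z^1}(X)$ is compactly generated by \ref{stratum}. The quotient $\QCoh_Z(X-Z^1)$ is compactly generated by induction on $r$. We conclude by \ref{extension}.
\end{proof}

\begin{theorem}\label{generation}
If $X$ is admissible, then $(X,\calC)$ is Thomason for every twist $\calC$.
\end{theorem}
\begin{proof}
Admissibility passes to the source of a representable morphism of stacks, because such a morphism is injective on stabilizers and has finite cohomological dimension. The twist $\calC$ becomes connective on its associated $\ZZ$-torsor, and a quasi-compact open part of this torsor is a surjective object of $\Et(X)$. By \ref{locality}$(b)$, it therefore suffices to treat connective twists.

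For $m\geq1$, the closed subset $V(m)\subseteq|X|$ consists of toral points by (A1). Let $N$ be as in (A2). By \ref{toral}, the pair $(X,\calC)$ is Thomason on a neighborhood of $V(N)$. Using \ref{locality}$(a)$, we may replace $X$ by $X[1/N]$ and assume that $X_0$ has finite cohomological dimension.

Let $\calA$ be the kernel of the localization $\QCoh_Z(X;\calC)\to\QCoh_Z(X_\QQ;\calC)$. Every $M\in\calA$ is the colimit of the fibers of multiplication by $m!$ on $M$. So $\calA$ is generated by the subcategories $\QCoh_{Z\cap V(m)}(X;\calC)$. These are unchanged when $X$ is replaced by a neighborhood of $V(m)$, so they are compactly generated by \ref{toral}. The quotient by $\calA$ is compactly generated by \ref{rational}. Now apply \ref{extension}.
\end{proof}

\section{Azumaya Algebras and Their Obstructions}\label{sec:brauer}

In this section, we construct Brauer classes which are not represented by Azumaya algebras, and we prove \ref{main} and \ref{automatic}. The construction rests on the fact that a single Brauer class on an unbounded square-zero extension can record infinitely many cohomology classes.

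\begin{lemma}\label{clutching}
Let $S$ be an ordinary stack, let $M\in\QCoh(S)$ be $1$-connective, and let $f:\calO_S\to M[2]$ be a morphism. Let $Y$ be the relative spectrum of the trivial square-zero extension $\calO_S\oplus M$. There is a class in $\Br^\dagger(Y)$ with the following property: if it is represented by an Azumaya algebra, then $f\otimes P=0$ for some perfect complex $P$ on $S$ with support $|S|$.
\end{lemma}
\begin{proof}
For connective $N$ we have $\calO_S\oplus N=\calO_S\times_{\calO_S\oplus N[1]}\calO_S$. A perfect module over this fiber product is the same as a pair of perfect $\calO_S$-modules with an equivalence between their extensions to $\calO_S\oplus N[1]$; see \cite[\S16.2]{SAG}. Take $N=M[1]$, and glue two copies of $\calO_S$ along the unit $1+f$ of $\calO_S\oplus M[2]$. We obtain a line bundle $\calL$ over $B=\calO_S\oplus M[1]$, together with a fiber sequence
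$$
\calL\longrightarrow\calL\otimes_B\calO_S\simeq\calO_S\xrightarrow{\ f\ }M[2].
$$

For each $\Spec A\to S$, consider the $\infty$-category of triples $(P',P,\theta)$, where $P'$ and $P$ are perfect $A$-modules and $\theta:P'\otimes B\simeq P\otimes\calL$ is a $B$-linear equivalence. It is a module over the $\infty$-category of perfect $(A\oplus M_A)$-modules, and a trivialization of $\calL$ over $A$ makes it free of rank one. The Ind-completions of these $\infty$-categories are therefore invertible and compatible with base change. They define a twist on $Y$.

Suppose that this twist is the stack of modules over an Azumaya algebra. The algebra, as a module over itself, is then a global triple $(P',P,\theta)$ which is locally a generator. In particular, $P$ has support $|S|$. The composite
$$
P'\longrightarrow P'\otimes B\xrightarrow{\ \theta\ }P\otimes\calL\longrightarrow P
$$
is the reduction of $\theta$, so it is an equivalence. Thus $P\otimes\calL\to P$ has a section, and $f\otimes P=0$.
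\end{proof}

\begin{lemma}\label{additive}
Let $k$ be a field of characteristic $p>0$. There are classes $\beta_j\in\HH^2(B_k\Ga,\calO)$, for $j\geq0$, such that for every non-zero perfect complex $Q$ on $B_k\Ga$ we have $\beta_j^j\otimes Q\neq0$ for all large $j$.
\end{lemma}
\begin{proof}
We adapt the computation of \cite[\S3]{HNR}. A representation of $\Ga$ is a module over $k[x_0,x_1,\dots]/(x_0^p,x_1^p,\dots)$ in which each element is killed by almost all $x_i$. Here $x_i$ is the divided power operator of order $p^i$. Let $R_j=k[x_j]/(x_j^p)$, with the other $x_i$ acting by zero, and let $\beta_j$ be the class of the exact sequence
$$
0\longrightarrow k\longrightarrow R_j\xrightarrow{\ x_j\ }R_j\longrightarrow k\longrightarrow0 .
$$
Its image in $\Ext^2_{R_j}(k,k)$ is the periodicity class, which is not nilpotent.

Represent $Q$ by a bounded complex of finite-dimensional representations. For large $j$, the operator $x_j$ acts on it by zero. The divided power operators of order strictly between $0$ and $p^j$ kill $R_j$, so $x_j$ acts on $R_j\otimes Q$ as $x_j\otimes1$. After restriction to $R_j$-modules, $\beta_j^j\otimes Q$ is therefore the tensor product of a power of the periodicity class with a complex of vector spaces which is not acyclic. This is non-zero.
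\end{proof}

\begin{lemma}\label{nilpotence}
Let $P$ be a perfect complex with support $|S|$ on an ordinary stack $S$, and let $u:J\to\calO_S$ be the fiber of $\calO_S\to P^\vee\otimes P$. Then there are integers $m,N\geq1$ such that $u^{\otimes m}$ vanishes on $S[1/N]$.
\end{lemma}
\begin{proof}
The map $u$ vanishes at every field-valued point. By the tensor nilpotence theorem \cite[3.6]{Th}, some tensor power of $u$ vanishes on an atlas. That power factors through the object $I$ attached to the atlas as in \ref{descendable}. The stack $S_\QQ$ has finite cohomological dimension \cite[2.1]{HR15}, so \ref{descendable} shows that some $u^{\otimes m}$ vanishes on $S_\QQ$. Since $J$ is perfect, $\Hom(J^{\otimes m},-)$ commutes with filtered colimits of quasi-coherent sheaves. Hence $u^{\otimes m}$ vanishes on some $S[1/N]$.
\end{proof}

\begin{proof}[Proof of \emph{\ref{main}}]
The implication $(i)\Rightarrow(iv)$ is \ref{generation}, and $(iv)\Rightarrow(v)$ is clear.

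\emph{$(i)$ implies $(ii)$ and $(iii)$.} In both statements $Y$ is admissible. We use To\"en's argument, in the form given in \cite[\S6]{Ch}. Let $\calC$ be a twist on $Y$, and let $p:\Spec A\to Y$ be an atlas which trivializes it. By \ref{generation} and \ref{tools}(a), the pullbacks of the compact objects of $\QCoh(Y;\calC)$ are compact generators of $\Mod_A$. The module $A$ lies in the thick subcategory generated by finitely many of them. So there is a compact object $P$ such that $p^*P$ is a compact generator. By flat descent, $P$ is a compact generator at every affine point of $Y$. Morita theory identifies $\calC$ with the stack of right modules over $\calA=\uHom(P,P)$. Since $\calC$ is invertible, $\calA$ is an Azumaya algebra \cite[11.5.3.4]{SAG}.

\emph{Each of $(ii)$ and $(iii)$ implies $(i)$.} Put $S=X_0$. The stacks $Y$ of \ref{clutching} are affine over $X$ and satisfy $Y_0=X_0$, so either hypothesis applies to them. We first deduce the following statement.
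\begin{itemize}
\item[$(\ast)$] Let $\phi_j:S_j\to S$ be a sequence of quasi-affine morphisms of ordinary stacks whose cohomological dimensions are bounded. Let $f_j\in\HH^{n_j}(S_j,F_j)$, where the $F_j$ are quasi-coherent sheaves and $n_j\to\infty$. Then there is a perfect complex $P$ with support $|S|$ such that $f_j\otimes\phi_j^*P=0$ for all large $j$.
\end{itemize}
Indeed, the connectivity of $M_j=\phi_{j*}F_j[n_j-2]$ tends to infinity. After discarding finitely many terms, $M=\bigoplus M_j\simeq\prod M_j$ is $1$-connective. The $f_j$ are then the components of a morphism $f:\calO_S\to M[2]$. Let $P$ be given by \ref{clutching}. Projecting $f\otimes P=0$ to the $j$-th factor, pulling back along $\phi_j$, and composing with the counit, we obtain $(\ast)$.

If (A1) fails, there is a quasi-affine morphism $B_k\Ga\to S$ for some field $k$ of positive characteristic \cite[4.2]{HNR}. Taking this morphism for every $\phi_j$, and $f_j=\beta_j^j$, we see that $(\ast)$ contradicts \ref{additive}.

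Suppose that (A2) fails. By \cite[2.6]{HR15}, the stack $S$ has a finitely presented stratification whose strata are quasi-affine over stacks $B\GL_n$. A stack has finite cohomological dimension if all strata of such a stratification do \cite[2.7]{HR15}. So there is a stratum $S'$ such that $S_j=S'[1/j!]$ has infinite cohomological dimension for every $j$. Each $S_j$ has affine diagonal and the resolution property.

Let $c\in\HH^n(S_j,F)$ with $n\geq1$. By \cite[C.1]{HNR}, this is a Yoneda extension class, so it vanishes after precomposition with some epimorphism onto $\calO_{S_j}$. By the resolution property, we may take the source of this epimorphism to be a vector bundle. Its kernel $E_1$ is a vector bundle, and $c$ factors through the boundary map $a_1:\calO\to E_1[1]$. We repeat this with the resulting class in $\HH^{n-1}(S_j,E_1^\vee\otimes F)$, and find that $c$ factors through a tensor product $a_1\otimes\cdots\otimes a_n$ of such maps. Now choose $c\neq0$ with $n\geq j^2$, and let $e_j:\calO\to\bigoplus_iE_i[1]$ have components $a_i$. Then $f_j=e_j^{\otimes j}$ is a class of degree $j$ on $S_j$ with $f_j^{\otimes j}\neq0$.

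Let $P$ be given by $(\ast)$, and let $u$, $m$ and $N$ be as in \ref{nilpotence}. For large $j$, the vanishing of $f_j\otimes\phi_j^*P$ means that $f_j$ lifts along $\mathrm{id}\otimes\phi_j^*u$. Hence $f_j^{\otimes m}$ factors through $\mathrm{id}\otimes\phi_j^*u^{\otimes m}$, which is zero for $j\geq N$. For $j\geq m$ this contradicts $f_j^{\otimes j}\neq0$.

\emph{$(v)$ implies $(i)$.} Since $X_0\to X$ is affine, $\QCoh(X_0)$ is compactly generated. Condition (A1) follows from \cite[1.1]{HNR}. As in the first part of the proof, there is a compact perfect complex $P$ on $X_0$ with full support. By \ref{nilpotence}, the structure sheaf of some $X_0[1/N]$ is a retract of the cofiber of $u^{\otimes m}$. This cofiber is a finite extension of the compact objects $J^{\otimes i}\otimes P^\vee\otimes P$. So the structure sheaf of $X_0[1/N]$ is compact, which is equivalent to finite cohomological dimension \cite[4.6]{HR17}.
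\end{proof}

\begin{proof}[Proof of \emph{\ref{automatic}}]
In case $(b)$, some $X_0[1/N]$ is a $\QQ$-stack, and \cite[2.1]{HR15} applies. In case $(c)$, condition $(v)$ of \ref{main} holds by \ref{toral} with $K=|X|$.

In case $(a)$, use \ref{toral} with the trivial twist to choose a Thomason neighborhood of $V(p)$ for every prime $p$. Since $X_0$ is noetherian, their union $X'$ is a finite union, so it is Thomason by \ref{locality}$(a)$. By \ref{main}, the stack $X'$ satisfies (A2). Its reduced complement is a $\QQ$-stack, and so has finite cohomological dimension. Hence $X$ satisfies (A2) by \cite[2.7]{HR15}.
\end{proof}

\end{document}
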